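\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\wT}{\widehat{T}}
\newcommand{\wt}{\widehat{\mathfrak{t}}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Bundles of small rank with a torus symmetry]{Bundles of small rank over projective
space with a one-parameter torus symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
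Let $E$ be a vector bundle of rank $r\le n/2$ over complex projective $n$-space which is
equivariant for some nontrivial action of $\CC^*$. We prove that $E$ has the Chern classes of
a direct sum of line bundles, and that it is such a sum if it is semistable. Thus Hartshorne's
splitting conjecture holds, in every rank, for semistable bundles with a $\CC^*$ symmetry.
For an arbitrary effective action of a two-dimensional torus, semistability is not needed once
$n\ge r^3/2$. The splitting theorems extend to principal bundles with connected reductive
structure group.
\end{abstract}

\maketitle

\section{Introduction}

Write $U=\CC^{n+1}\setminus\{0\}$, and let $\pi:U\to\PP^n$ be the projection. Let $T$ be an
algebraic torus acting on $\PP^n$, and let $d$ be the dimension of its image in
${\rm PGL}(n+1,\CC)$. Choose coordinates $x_0,\ldots,x_n$ and a lift of the action to a diagonal
action on $U$. Together with the scalars, this gives an action of $\wT=T\times\CC^*$ on $U$. Let
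$v_i$ be the character through which $\wT$ acts on the $i$-th coordinate, and let $o_i\in\PP^n$
be the $i$-th coordinate point. Characters are regarded as linear forms on the Lie algebra $\wt$
of $\wT$. If $e\in\wt$ is the generator of the scalars, then $v_i(e)=1$ for all $i$, and the
$v_i$ span a space of dimension $d+1$. A character $\ell$ of $\wT$ defines a $T$-equivariant line
bundle $\OO_\ell=(U\times\CC_\ell)/\CC^*$, of degree $\ell(e)$.

A vector bundle is called \emph{split} if it is a direct sum of line bundles. Stability and
semistability refer to slopes.

Hartshorne conjectured that a vector bundle of rank two over $\PP^n$ splits when $n\ge7$
\cite[Conjecture 6.3]{Har}. The same is expected in every rank $r<n/3$; see the introduction of
\cite{BFL}. This problem is one of the main motivations for the study of torus equivariant
bundles. When $d=n$, Kaneyama \cite{Kan} and Klyachko \cite{Kly} showed that equivariant bundles
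of rank $r<n$ split. Ilten and S\"uss \cite{IS} proved splitting for $r<\min\{n,d+3\}$ when $T$
is the torus that rescales $d$ of the coordinates independently. Biswas, Dey and Poddar
\cite{BDP} classified equivariant principal bundles over nonsingular toric varieties, and asked
for a version of the theorem of Ilten and S\"uss for principal bundles. The case $d=n$ is treated
in \cite{DKBDP} and \cite{HuK}.

In all these results the action is of a special kind, and the rank is at most $d+2$. Our goal
is to remove both restrictions. The first theorem applies to every nontrivial action, in
particular to every nontrivial action of $\CC^*$. Let $h$ denote the hyperplane class.

\begin{theorem}\label{roots}
Assume $d\ge1$. Let $E$ be a $T$-equivariant vector bundle of rank $r$ over $\PP^n$, with
$2r\le n$. Then there are characters $\ell_1,\ldots,\ell_r$ of $\wT$ such that $E$ and
$\bigoplus_a\OO_{\ell_a}$ have the same isotropy representation at each $o_i$, and
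$$
c(E)\,=\,\prod_{a=1}^r\bigl(1+\ell_a(e)h\bigr).
$$
In particular, the Chern roots of $E$ are integers.
\end{theorem}

\begin{theorem}\label{main}
Let $E$ be a $T$-equivariant vector bundle of rank $r$ over $\PP^n$, with $2r\le n$.
\begin{enumerate}
\item If $d\ge1$ and $E$ is semistable, then $E\cong\OO(k)^{\oplus r}$ for some $k$.
\item If $d\ge2$ and $n\ge r(r-1)^2/2$, then $E$ splits.
\end{enumerate}
\end{theorem}

The range $2r\le n$ contains the conjectured one. For $r=2$ and $r=3$ the bounds in both theorems
are optimal; see Example \ref{sharp}. It follows that the symmetry group of a stable bundle of
rank $2\le r\le n/2$ contains no nontrivial torus; see Corollary \ref{sym}. For actions with
finitely many fixed points we also exclude simple bundles; see Proposition \ref{simple}. We do
not settle the case of an arbitrary unstable bundle with $d=1$; see Remark \ref{open}.

In Theorem \ref{principal} we extend both parts of Theorem \ref{main} to principal $G$-bundles
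with $G$ connected and reductive. In the corresponding ranges, these bundles are classified by
homomorphisms $\wT\to G$.

The method uses no quotient of $\PP^n$ by $T$. In section \ref{ops} we attach to each
$\theta\in\wt$ a matrix valued differential form $M_\theta$ on $U$, linear in $\theta$, such that
$M_e$ is the curvature of $E$. These matrices commute up to a homotopy whose holomorphic degree
is controlled. Because $\OO(-p)$ has no cohomology for $1\le p\le n$, traces of products of at
most $n$ of them have well-defined numerical values. The determinant of a pencil of commuting
matrices is a product of linear forms. In section \ref{poly} we deduce this property from a
single identity of degree $2r$, which is therefore available when $2r\le n$.

The use of a connection and a contraction operator to study equivariant bundles goes back to
Bott \cite{Bo} and Carrell--Lieberman \cite{CL}. Here we contract with the Euler field, rather
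than with the vector fields of the action. The homotopy commutativity is in the spirit of
Kapranov's work on the Atiyah class \cite{Kap}.

We use two known theorems repeatedly. The first is the criterion of Horrocks: a vector bundle
over $\PP^n$ splits if its restriction to some plane splits
\cite[Chapter I, Theorem 2.3.2]{OSS}. The second is due to Heinzner and Kutzschebauch.

\begin{theorem}[\cite{HK}]\label{hk}
Let a complex reductive group $K$ act linearly on $\CC^m$, and let $G$ be a complex linear
algebraic group. Every $K$-equivariant holomorphic principal $G$-bundle over $\CC^m$ is
equivariantly isomorphic to the product of $\CC^m$ with the fiber over the origin.
\end{theorem}

\section{Operators attached to the action}\label{ops}

For $\theta\in\wt$, let
$$
X_\theta\,=\,\sum_{i=0}^n v_i(\theta)\,x_i\frac{\partial}{\partial x_i}
$$
be the corresponding holomorphic vector field on $U$. Let $\iota$ denote contraction with the
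Euler field $X_e$.

\begin{defn}
Let $\mc R$ be the sheaf on $\PP^n$ whose sections over an open set $W$ are the smooth complex
differential forms on $\pi^{-1}(W)$ which are invariant under the scalars and are annihilated by
contraction with $\overline{X_e}$. A form of type $(p,q)$ is given the \emph{degree} $q-p$. Put
$$
D\,=\,\db+\iota .
$$
\end{defn}

On the chart $x_0\ne0$, the algebra $\mc R$ is generated over the smooth functions by the forms
$dx_i/x_0$ and $d(\overline{x_j/x_0})$. So its sections of type $(p,q)$ are the sums
\begin{equation}\label{local}
\sum_{|I|=p}\alpha_I\wedge dx_I ,
\end{equation}
where $\alpha_I$ is a smooth $(0,q)$-form on $\PP^n$ with values in $\OO(-p)$. The operator $D$
is an odd derivation of $\mc R$ of degree one, and $D^2=0$. The part of $\mc R$ of degree zero
is commutative. Forms pulled back from $\PP^n$ belong to $\mc R$, and $D=\db$ on them.

Let $R$ be the algebra of global sections of $\mc R$. Let $R_p\subset R$ be the subcomplex
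spanned by the forms of type $(p',q)$ with $p'\le p$. Then $R_pR_{p'}\subset R_{p+p'}$. By a
\emph{cycle} we mean an element of degree zero which is annihilated by $D$.

\begin{lemma}\label{value}
Let $p\le n$, and let $f\in R_p$ be a cycle. There is a unique complex number
$\langle f\rangle$ such that $f-\langle f\rangle\in DR_p$. It is linear in $f$ and independent of
$p$. Moreover, the following hold.
\begin{enumerate}
\item If $f\in R_p$ and $f'\in R_{p'}$ are cycles and $p+p'\le n$, then
$\langle ff'\rangle=\langle f\rangle\langle f'\rangle$.
\item If $f$ does not involve $dx_i$, then $\langle f\rangle$ is the value at $o_i$ of the
component of $f$ of type $(0,0)$.
\item If $\omega$ is the curvature form of the standard metric on $\OO(1)$, then
$\langle\omega\rangle=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{local}, the quotient $R_p/R_{p-1}$ is a shift of the Dolbeault complex of a direct sum
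of copies of $\OO(-p)$. It is acyclic for $1\le p\le n$. The complex $R_0$ is the Dolbeault
complex of $\OO$. Hence $H^0(R_p)=\CC\cdot1$ for $p\le n$, which gives the first assertions.

If $f=\langle f\rangle+Dg$ and $f'=\langle f'\rangle+Dg'$, with $g\in R_p$ and $g'\in R_{p'}$,
then
$$
ff'-\langle f\rangle\langle f'\rangle\,=\,D\bigl(gf'+\langle f\rangle g'\bigr)\,\in\,DR_{p+p'} .
$$
This proves (1).

The forms not involving $dx_i$ make up a subcomplex of $R_n$. The same filtration shows that its
$H^0$ is $\CC\cdot 1$. So in (2) we can write $f=\langle f\rangle+Dg$, where $g$ does not involve
$dx_i$. Let $\sum_{j\ne i}g_j\,dx_j$ be the component of $g$ of type $(1,0)$. The component of
$Dg$ of type $(0,0)$ is $\sum_{j\ne i}x_jg_j$, and this vanishes at $o_i$.

Finally, $\gamma=\partial\log\sum|x_i|^2$ belongs to $R_1$. We have $\iota\gamma=1$ and
$\db\gamma=-\omega$. Hence $\omega=1-D\gamma$.
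\end{proof}

For $\theta\in\wt$, let $l_\theta$ be the Lie derivative along $X_\theta$, and put
$$
k_\theta\,=\,\sum_{i=0}^n v_i(\theta)\,dx_i\wedge\frac{\partial}{\partial x_i} .
$$
Here $\partial/\partial x_i$ acts on the coefficients of a form written in terms of the $dx_j$
and $d\bar x_j$. Both operators commute with the scalars and, up to sign, with contraction by
$\overline{X_e}$. So $l_\theta$ is an even and $k_\theta$ is an odd derivation of $\mc R$. All
commutators below are graded commutators. For $\theta,\phi\in\wt$ we have
\begin{equation}\label{cartan}
[D,k_\theta]=l_\theta,\qquad [l_\theta,k_\phi]=0,\qquad [l_\theta,l_\phi]=0,\qquad
[D,l_\theta]=0 .
\end{equation}
These are identities between derivations, so it is enough to evaluate them on functions and on
the forms $dx_j$ and $d\bar x_j$. There they are immediate.

Now let $E$ be a $T$-equivariant vector bundle of rank $r$ over $\PP^n$. Then $\pi^*E$ is
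$\wT$-equivariant. The operator $D$ extends to $\mc R\otimes_{\OO}E$ and to
$\mc R\otimes_{\OO}\End E$, acting on coefficients in holomorphic frames of $E$. Let $A$ be the
algebra of global sections of $\mc R\otimes_{\OO}\End E$. Define $A_p$ and the cycles of $A$ as
for $R$. The trace $\tr:A_p\to R_p$ commutes with $D$.

We lift $l_\theta$ and $k_\theta$ to $\mc R\otimes E$. For a local holomorphic section $s$ of $E$,
viewed as a section of $\pi^*E$, put
$$
(L_\theta s)(x)\,=\,\frac{d}{du}\Big|_{u=0}\exp(-u\theta)\cdot s\bigl(\exp(u\theta)x\bigr).
$$
This is again a holomorphic section of $E$, since $\wT$ commutes with the scalars. Choose any
Hermitian metric on $E$, let $\nabla$ be the pullback to $U$ of its Chern connection, and put
$$
K_\theta s\,=\,\sum_{i=0}^n v_i(\theta)\,dx_i\otimes\nabla_{\partial/\partial x_i}\,s .
$$
Extend $L_\theta$ and $K_\theta$ to $\mc R\otimes E$ by the Leibniz rule over $l_\theta$ and
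$k_\theta$ respectively. In a local holomorphic frame of $E$,
\begin{equation}\label{frame}
L_\theta=l_\theta+B_\theta,\qquad K_\theta=k_\theta+\Gamma_\theta,\qquad
\Gamma_\theta=\sum_{i=0}^n v_i(\theta)\,\Gamma_i\,dx_i .
\end{equation}
Here $B_\theta$ is a matrix of holomorphic functions, and $\sum\Gamma_i\,dx_i$ is the pullback of
the connection matrix. We have $[D,L_\theta]=0$ because $B_\theta$ is holomorphic, and
$[L_\theta,L_\phi]=0$ because $\wT$ is abelian.

\begin{defn}
For $\theta\in\wt$, put $M_\theta\,=\,[D,K_\theta]-L_\theta$.
\end{defn}

By \eqref{cartan} and \eqref{frame}, in a local holomorphic frame we have
\begin{equation}\label{M}
M_\theta\,=\,D\Gamma_\theta-B_\theta\,=\,\db\Gamma_\theta+\sum_{i=0}^n
v_i(\theta)\,x_i\Gamma_i-B_\theta .
\end{equation}
So the globally defined operator $M_\theta$ is linear over $\mc R$. It is a cycle in $A_1$, and
it depends linearly on $\theta$.

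\begin{lemma}\label{commute}
For all $\theta,\phi\in\wt$, we have $[M_\theta,M_\phi]\in DA_2$.
\end{lemma}

\begin{proof}
Since $[D,M_\phi]=0$, the Jacobi identity gives
$$
[[D,K_\theta],M_\phi]\,=\,[D,[K_\theta,M_\phi]] .
$$
Since $L_\theta$ commutes with $D$ and with $L_\phi$, we also have
$$
[L_\theta,M_\phi]\,=\,[D,[L_\theta,K_\phi]] .
$$
Therefore $[M_\theta,M_\phi]=[D,N]$, where
$$
N\,=\,[K_\theta,M_\phi]-[L_\theta,K_\phi] .
$$
As $[l_\theta,k_\phi]=0$, the globally defined operator $N$ is given in a local frame by the
matrix
$$
k_\theta(M_\phi)+[\Gamma_\theta,M_\phi]-l_\theta(\Gamma_\phi)+k_\phi(B_\theta)
-[B_\theta,\Gamma_\phi] .
$$
Its entries are sums of forms of types $(1,0)$ and $(2,1)$. Hence $N\in A_2$, and the operator
$[D,N]$ is the element $DN$ of $A$.
\end{proof}

\section{The characteristic polynomial}\label{poly}

Throughout this section $2r\le n$. An element $Y\in A$ of degree zero is locally a matrix over a
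commutative ring. So it has a determinant, an adjugate, and coefficients
$\sigma_k(Y)=\tr\bigwedge^kY$. If $Y\in A_1$ is a cycle, then $\sigma_k(Y)$ is a cycle in $R_k$.
Indeed, Newton's formulas express it in terms of the cycles $\tr Y^j\in R_j$.

\begin{defn}
The \emph{characteristic polynomial} of $E$ is
$$
P(z,\theta)\,=\,\bigl\langle\det(z-M_\theta)\bigr\rangle,\qquad z\in\CC,\ \theta\in\wt .
$$
It is homogeneous of degree $r$ in $(z,\theta)$, and monic in $z$.
\end{defn}

\begin{lemma}\label{special}
The polynomial $P$ has the following properties.
\begin{enumerate}
\item If $v_i(\theta)=0$, then $P(z,\theta)$ is the characteristic polynomial of $\theta$ acting
on the fiber of $\pi^*E$ at a point over $o_i$.
\item If $c(E)=\sum_k c_kh^k$, then $P(z,e)=\sum_k(-1)^kc_kz^{r-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $v_i(\theta)=0$. By \eqref{M}, the form $M_\theta$ does not involve $dx_i$, and its
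component of type $(0,0)$ has the value $-B_\theta(o_i)$ at $o_i$. The group $\exp(u\theta)$
fixes the points over $o_i$. By the definition of $L_\theta$, the matrix of $\theta$ on the fiber
is therefore $-B_\theta(o_i)$. Now (1) follows from Lemma \ref{value}(2).

We have $B_e=0$ and $\sum x_i\Gamma_i=0$. So $M_e$ is the curvature of the Chern connection. By
Chern--Weil theory, the form $\sigma_k(M_e)-c_k\omega^k$ on $\PP^n$ is $d$-exact. By Hodge theory
it is then $\db$ of a form of type $(k,k-1)$, so it lies in $DR_k$. Parts (1) and (3) of Lemma
\ref{value} give $\langle\sigma_k(M_e)\rangle=c_k$.
\end{proof}

The next lemma is the place where the bound $2r\le n$ is needed.

\begin{lemma}\label{pde}
Fix $\phi\in\wt$, and let a prime denote the derivative with respect to $\theta$ in the direction
$\phi$. There is a polynomial $Q(z,\theta)$ such that
\begin{equation}\label{eq:pde}
PP''-(P')^2\,=\,P\,\partial_zQ-Q\,\partial_zP .
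\end{equation}
\end{lemma}

\begin{proof}
Put $Y=z-M_\theta$ and $C=M_\phi$, so that $Y'=-C$. Let $J$ be the adjugate of $Y$, and set
$$
\chi=\det Y,\qquad \psi=\tr(JC^2).
$$
We claim that
\begin{equation}\label{univ}
\chi\chi''-(\chi')^2=-\tr(JCJC),\qquad
\chi\,\partial_z\psi-\psi\,\partial_z\chi=-\tr(J^2C^2).
\end{equation}
These are polynomial identities in the entries of two arbitrary $r\times r$ matrices $Y$ and $C$.
So it suffices to check them for complex matrices with $Y$ invertible. After division by $\chi^2$
they become
$$
(\log\det Y)''=-\tr(Y^{-1}CY^{-1}C),\qquad \partial_z\tr(Y^{-1}C^2)=-\tr(Y^{-2}C^2),
$$
which follow from the rules for differentiating the determinant and the inverse.

By the Cayley--Hamilton theorem,
$$
J\,=\,\sum_{k=0}^{r-1}(-1)^k\sigma_{r-1-k}(Y)\,Y^k .
$$
Thus $J$ is a cycle in $A_{r-1}$. By Lemma \ref{commute} we have $[Y,C]\in DA_2$, and hence
$$
[Y^k,C]\,=\,\sum_{j=0}^{k-1}Y^j[Y,C]\,Y^{k-1-j}\,\in\,DA_{k+1}.
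$$
It follows that $[J,C]\in DA_r$. Subtracting the identities \eqref{univ}, we obtain
\begin{equation}\label{diff}
\chi\chi''-(\chi')^2-\chi\,\partial_z\psi+\psi\,\partial_z\chi\,=\,\tr\bigl(J[J,C]C\bigr)
\,\in\,DR_{2r}.
\end{equation}

The elements $\chi$, $\chi'$, $\chi''$ and $\partial_z\psi$ are cycles in $R_r$. The elements
$\psi$ and $\partial_z\chi$ are cycles in $R_{r+1}$ and $R_{r-1}$ respectively. Since $2r\le n$,
Lemma \ref{value}(1) applies to each of the four products in \eqref{diff}. The map
$\langle\,\cdot\,\rangle$ is linear, so it commutes with differentiation in $z$ and $\theta$.
This gives \eqref{eq:pde} with $Q=\langle\psi\rangle$.
\end{proof}

\begin{lemma}\label{linear}
There are complex linear forms $\ell_1,\ldots,\ell_r$ on $\wt$ such that
$$
P(z,\theta)\,=\,\prod_{a=1}^r\bigl(z-\ell_a(\theta)\bigr).
$$
\end{lemma}

\begin{proof}
Choose a small ball in $\wt$ on which the discriminant of the square-free part of $P$ does not
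vanish. Over this ball,
$$
P\,=\,\prod_b\bigl(z-\lambda_b(\theta)\bigr)^{r_b},
$$
where the $\lambda_b$ are holomorphic and take pairwise distinct values. Dividing \eqref{eq:pde}
by $P^2$, we get
$$
-\sum_b r_b\left(\frac{\lambda_b''}{z-\lambda_b}+\frac{(\lambda_b')^2}{(z-\lambda_b)^2}\right)
\,=\,\partial_z\Bigl(\frac QP\Bigr).
$$
The derivative of a rational function of $z$ has no residues. Hence $\lambda_b''=0$ for every
$b$. This holds for every direction $\phi$, so each $\lambda_b$ is an affine function. The
factorization is then an identity of polynomials. Its factors are homogeneous because $P$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{roots}]
Take the forms $\ell_a$ of Lemma \ref{linear}. Lemma \ref{special}(2) gives the formula for
$c(E)$. The kernel of $v_i$ in $\wT$ maps isomorphically onto $T$. By Lemma \ref{special}(1), the
restrictions of the $\ell_a$ to its Lie algebra are the weights of $E$ at $o_i$. In particular,
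each $\ell_a$ takes integer values on the cocharacters annihilated by $v_i$.

It remains to show that $\ell_a$ is a character. Since $d\ge1$, there are $i,j$ with
$v_i\ne v_j$. These forms are not proportional, as $v_i(e)=v_j(e)=1$. So $e$ is the sum of a
rational vector in $\ker v_i$ and a rational vector in $\ker v_j$. Therefore $\ell_a(e)$ is
rational. It is a root of the monic integral polynomial $P(z,e)$, so it is an integer. The
cocharacter lattice of $\wT$ is generated by $e$ and the cocharacters annihilated by $v_i$.
Hence $\ell_a$ is integral.
\end{proof}

\section{Splitting of vector bundles}\label{vect}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Put $d_a=\ell_a(e)$. By Theorem \ref{roots} these are integers, and
$$
2rc_2-(r-1)c_1^2\,=\,-\sum_{a<b}(d_a-d_b)^2 .
$$
Bogomolov's inequality says that the left hand side is nonnegative for a semistable bundle
\cite[Theorem 7.3.1]{HL}. So all $d_a$ are equal to one integer $k$, and $E(-k)$ is semistable
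with vanishing Chern classes. On a projective manifold, such a bundle is a successive extension
of unitary flat bundles \cite[Theorems 1 and 2]{Si}. Since $\PP^n$ is simply connected and
$H^1(\PP^n,\OO)=0$, the bundle $E(-k)$ is trivial.
\end{proof}

\begin{corollary}\label{sym}
Let $2\le r\le n/2$.
\begin{enumerate}
\item If $E$ is a stable bundle of rank $r$ over $\PP^n$, then the identity component of
$$S\,=\,\{g\in{\rm PGL}(n+1,\CC)\mid g^*E\cong E\}$$ is unipotent, and
$\dim H^1(\PP^n,\End E)\ge n(n+3)/2$.
\item Every moduli space of stable bundles of rank $r$ and fixed Chern classes over $\PP^n$ has
topological Euler characteristic zero.
\end{enumerate}
\end{corollary}

\begin{proof}
The vector bundle automorphisms of $E$ that cover some automorphism of $\PP^n$ form a linear
algebraic group with image $S$. Every torus in $S$ is the image of a torus in this group. So by
Theorem \ref{main}(1), the group $S$ contains no nontrivial torus. Its identity component is then
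unipotent, and $\dim S\le n(n+1)/2$. In the Atiyah sequence of $E$, the connecting map
$H^0(\PP^n,T\PP^n)\to H^1(\PP^n,\End E)$ has the Lie algebra of $S$ as its kernel. This proves
(1). By (1), a nontrivial subgroup $\CC^*\subset{\rm PGL}(n+1,\CC)$ acts on the moduli space
without fixed points, which gives (2).
\end{proof}

\begin{proposition}\label{simple}
Suppose $\CC^*$ acts on $\PP^n$ with finitely many fixed points. Then every equivariant vector
bundle $E$ of rank $2\le r\le n/2$ has an endomorphism which is not a scalar.
\end{proposition}

\begin{proof}
Let $\lambda\in\wt$ generate the action, and number the coordinates so that the weights
$w_i=v_i(\lambda)$ satisfy $w_0<\cdots<w_n$. Put $\theta_i=\lambda-w_ie$, so that
$v_i(\theta_i)=0$. With the $\ell_a$ of Theorem \ref{roots}, define
$$
\delta(w)\,=\,\max_{a,b}\,(\ell_a-\ell_b)(\lambda-we).
$$
This is a convex function of $w\in\mathbb R$. The operators $L_\theta$ act on the sections of each
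$(\End E)(k)$, and $L_e$ acts on these by $k$.

On the chart $x_0\ne0$, the action contracts to $o_0$. So eigenvectors in the fiber at $o_0$ lift
to an algebraic eigenframe of $E$ over this chart. Such a frame gives an endomorphism of rank one
over the chart with $L_{\theta_0}$-eigenvalue $-\delta(w_0)$. Multiplying it by a suitable power
of $x_0$, we get a global section $\nu$ of some $(\End E)(k)$, with the same eigenvalue, which
does not vanish identically on $x_0=0$. The $L_{\theta_1}$-eigenvalue of $\nu$ is
$-\delta(w_0)-(w_1-w_0)k$.

Restrict $\nu$ to the affine space $\{x_0=0,\ x_1\ne0\}$. The coordinates of this space have
positive $L_{\theta_1}$-eigenvalues. Over it, $(\End E)(k)$ has an eigenframe with eigenvalues at
least $-\delta(w_1)$. So the eigenvalue of $\nu$ is at least $-\delta(w_1)$. The same argument
applies at $o_n$ to the inverse action. We obtain maps $E\to E(k)$ and $E\to E(k')$ of generic
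rank one, with
$$
k\,\le\,\frac{\delta(w_1)-\delta(w_0)}{w_1-w_0},\qquad
k'\,\le\,-\frac{\delta(w_n)-\delta(w_{n-1})}{w_n-w_{n-1}} .
$$
By convexity $k+k'\le0$, so one of $k,k'$ is nonpositive. Hence $E$ has an endomorphism of
generic rank one.
\end{proof}

We turn to the second part of Theorem \ref{main}. The following criterion is known; see \cite{EF}
and \cite{BR}. We give the short proof because we need it for an arbitrary line.

\begin{lemma}\label{line}
Let $E$ be a vector bundle over $\PP^n$, $n\ge2$, and let $L$ be a line with
$E|_L\cong\bigoplus_a\OO_L(b_a)$. If $\sum_ab_a^2\le c_1^2-2c_2$, then $E$ splits.
\end{lemma}

\begin{proof}
By the criterion of Horrocks we may assume $n=2$. Let $V=\bigoplus_a\OO(b_a)$. For every $k$,
$$
h^0(E(k))-h^0(E(k-1))\,\le\,h^0(E(k)|_L)\,=\,h^0(V(k))-h^0(V(k-1)),
$$
with equality exactly when every section of $E(k)|_L$ extends to $\PP^2$. For large $k$, the
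Riemann--Roch theorem gives
$$
h^0(E(k))-h^0(V(k))\,=\,\tfrac12\Bigl(c_1^2-2c_2-\sum_ab_a^2\Bigr)\,\ge\,0 .
$$
So equality holds above for every $k$. An isomorphism $V|_L\to E|_L$ therefore extends to a map
$V\to E$. Its determinant is a constant, and this constant is nonzero.
\end{proof}

\begin{lemma}\label{edge}
In the situation of Theorem \ref{roots}, suppose that $E$ does not split. If $v_i\ne v_j$, then
there are $a,b$ such that
$$
\ell_a-\ell_b\,=\,sv_i+tv_j\quad\text{with}\quad st<0 .
$$
\end{lemma}

\begin{proof}
Let $L$ be the line through $o_i$ and $o_j$. A torus equivariant vector bundle over $\PP^1$ is a
direct sum of equivariant line bundles \cite{Ku}. So $E|_L\cong\bigoplus_a\OO_{m_a}|_L$ for some
characters $m_a$ of $\wT$. Compare the weights at $o_i$ and at $o_j$. After renumbering the
$m_a$, there is a permutation $\tau$ with
$$
m_a=\ell_a\ \text{ on }\ker v_i,\qquad m_a=\ell_{\tau(a)}\ \text{ on }\ker v_j .
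$$
Call $a$ and $b$ equivalent if $\ell_a-\ell_b$ lies in the span of $v_i$ and $v_j$. Then $\tau$
preserves each equivalence class.

Write $e=\alpha+\beta$ with rational vectors $\alpha\in\ker v_i$ and $\beta\in\ker v_j$. Then
$v_j(\alpha)=v_i(\beta)=1$ and $m_a(e)=\ell_a(\alpha)+\ell_{\tau(a)}(\beta)$. If
$\ell_a-\ell_b=sv_i+tv_j$, then this form takes the value $t$ at $\alpha$ and $s$ at $\beta$.

Suppose that $st\ge0$ for all equivalent $a,b$. Then, within each class, the numbers
$\ell_a(\alpha)$ and $\ell_a(\beta)$ are similarly ordered. The rearrangement inequality gives
$\sum_a\ell_a(\alpha)\ell_{\tau(a)}(\beta)\le\sum_a\ell_a(\alpha)\ell_a(\beta)$. Hence
$$
\sum_am_a(e)^2\,\le\,\sum_a\ell_a(e)^2\,=\,c_1^2-2c_2 .
$$
So $E$ splits by Lemma \ref{line}, a contradiction.
\end{proof}

The next two lemmas deal with actions having a large fixed locus. The reduction of the second
lemma to a statement about subbundles of split bundles follows \cite[Section 8]{IS}.

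\begin{lemma}\label{sub}
Let $0\to F\to V\to F'\to0$ be an exact sequence of vector bundles over $\PP^m$, $m\ge2$. If $V$
splits and has rank at most $m$, then $F$ and $F'$ split.
\end{lemma}

\begin{proof}
Use induction on the rank of $V$. We may assume that $F$ and $F'$ are nonzero and, after a twist,
that $V=\OO\oplus V'$. The inclusion of $\OO$ gives a section $s$ of $F'$. The projection to
$\OO$ gives a section $s^*$ of $F^*$. If $s(x)=0$, then $F_x$ contains the vector $(1,0)$, so
$s^*(x)\ne0$. Thus the two zero sets are disjoint. If both were nonempty, their codimensions would
add up to at most $m$, and they would meet. So one of them is empty.

Dualizing the sequence if necessary, we may assume that $s$ has no zeros. Then
$$
0\to F\to V'\to F'/\OO s\to0
$$
is an exact sequence of vector bundles. By induction $F$ and $F'/\OO s$ split. So does $F'$,
because line bundles over $\PP^m$ have no $H^1$.
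\end{proof}

\begin{lemma}\label{fixed}
Let $r\ge2$. Suppose that a nontrivial action of $\CC^*$ on $\PP^n$ fixes pointwise a linear
subspace $H$ of dimension $r$. Then every equivariant vector bundle $E$ of rank $r$ splits.
\end{lemma}

\begin{proof}
By the criterion of Horrocks, it suffices to show that $E|_H$ splits. Restrict to the span of $H$
and a fixed point in another component of the fixed locus. Then $n=r+1$, and the action is
$t[x:y]=[x:t^wy]$, with $x\in\CC^{r+1}$ and $w\ne0$. The group of $w$-th roots of unity acts
trivially on the base. Twisting its isotypic summands in $E$ by characters of $\CC^*$, we may
assume that it acts trivially on $E$. So we may take $w=1$.

Now $\pi^*E$ is equivariant for the action $(s,t)(x,y)=(sx,ty)$ of $(\CC^*)^2$. Over the set
$x\ne0$, it descends along the first factor to a bundle $F$ over $H\times\CC$, which is
equivariant for the second factor. Write $F_y=F|_{H\times\{y\}}$.

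The bundle $F_1$ is associated with the module of sections of $\pi^*E$ over
$\CC^{r+1}\times\{1\}$. This module is graded and projective, hence graded free. So $F_1$ splits.
On the other hand, the weight summands of $F_0$ are twists of the weight summands of $E|_H$.

Decompose the direct image of $F$ on $H$ into its weight spaces $F^k$. Multiplication by $y$ gives
injections $F^k\to F^{k+1}$ whose cokernels are the weight summands of $F_0$. We have $F^k=0$ for
$k\ll0$ and $F^k\cong F_1$ for $k\gg0$. So the $F^k$ form a filtration of $F_1$ by subbundles.
By Lemma \ref{sub} and descending induction on $k$, all $F^k$ and all $F^{k+1}/F^k$ split. Hence
$E|_H$ splits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose that $E$ does not split, so that $r\ge2$. Regard $v_0,\ldots,v_n$ as points of the real
affine space of linear forms with value $1$ at $e$. They are not collinear, since $d\ge2$.

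No line in this space contains $v_j$ for more than $r$ indices $j$. Otherwise, choose a
cocharacter of $\wT$ which is annihilated by these $v_j$ but not by all of $v_0,\ldots,v_n$. It
acts nontrivially on $\PP^n$ and fixes a linear subspace of dimension $r$, contrary to Lemma
\ref{fixed}.

Fix $i$. By Lemma \ref{edge}, whenever $v_j\ne v_i$, the linear span of $v_i$ and $v_j$ is the
span of $v_i$ and some $\ell_a-\ell_b$. So there are at most $\binom r2$ lines joining $v_i$ to
the other points. These lines contain all the $v_j$, and each of them accounts for at most $r-1$
indices $j\ne i$. Therefore
$$
n\,\le\,\binom r2(r-1).
$$
By hypothesis, equality holds. As $n\ge2r$, this forces $r\ge3$. Equality means that there are
exactly $\binom r2$ lines, that each accounts for exactly $r-1$ indices, and that no index is
counted twice. In particular $v_j\ne v_i$ for $j\ne i$.

This is true for every $i$. So $v_0,\ldots,v_n$ are distinct, they are not collinear, and every
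line through two of them contains a third. The Sylvester--Gallai theorem says that no finite
subset of a real affine space has these properties.
\end{proof}

\begin{example}\label{sharp}
The null correlation bundle over $\PP^3$ has rank two, is stable, and has total Chern class
$1+h^2$ \cite{OSS}. It is homogeneous under ${\rm Sp}(4,\CC)$. The bundle of Horrocks over $\PP^5$
has rank three, is stable, and has total Chern class $1+3h^2$. It is equivariant for an action of
${\rm SL}(3,\CC)$ \cite{Ho,AO}. In both cases $n=2r-1$, and a maximal torus has $d=2$. Hence for
$r=2$ and $r=3$ none of the bounds in Theorems \ref{roots} and \ref{main} can be improved.
\end{example}

\section{Principal bundles}\label{princ}

Let $G$ be a connected complex reductive group. Let $r(G)$ be the smallest integer $r$ such that
$G$ has a faithful representation all of whose irreducible summands have dimension at most $r$.
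For example, $r(G)\le r$ if $G\subset{\rm GL}(r,\CC)$.

\begin{defn}
For a homomorphism $\rho:\wT\to G$, let $\wT$ act on $U\times G$ by $t(x,g)=(tx,\rho(t)g)$. Put
$$
\mc E_\rho\,=\,(U\times G)/\CC^* .
$$
This is a $T$-equivariant principal $G$-bundle over $\PP^n$. It has an equivariant reduction of
structure group to any maximal torus containing the image of $\rho$.
\end{defn}

\begin{theorem}\label{principal}
Let $r=r(G)$ satisfy $2r\le n$, and let $\mc E$ be a $T$-equivariant principal $G$-bundle over
$\PP^n$. Assume one of the following:
\begin{enumerate}
\item $d\ge1$ and $\mc E$ is semistable;
\item $d\ge2$ and $n\ge r(r-1)^2/2$.
\end{enumerate}
Then $\mc E$ is equivariantly isomorphic to $\mc E_\rho$ for a homomorphism $\rho:\wT\to G$, which
is unique up to conjugation. In case $(1)$, the homomorphism $\rho$ maps the scalars into the
center of $G$.
\end{theorem}

\begin{proof}
Let $W=\bigoplus_jW_j$ be a faithful representation with irreducible summands of dimension at most
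$r$. The associated vector bundles $\mc E(W_j)$ are $T$-equivariant. The center of $G$ acts on
each $W_j$ by scalars. In characteristic zero, a representation with this property takes
semistable principal bundles to semistable vector bundles \cite[Theorem 3.18]{RR}. So in both
cases Theorem \ref{main} shows that each $\mc E(W_j)$ splits. Hence $\pi^*\mc E(W)$ is trivial.

After choosing a trivialization, $\pi^*\mc E$ is a reduction to $G$ of the trivial
${\rm GL}(W)$-bundle over $U$. It is therefore given by a morphism $U\to{\rm GL}(W)/G$. The target
is affine because $G$ is reductive, so the morphism extends to $\CC^{n+1}$. Thus $\pi^*\mc E$
extends to a principal $G$-bundle $\overline{\mc E}$ over $\CC^{n+1}$. The total space of
$\overline{\mc E}$ is smooth and affine, and the fiber over $0$ has codimension at least two.
Consequently the action of $\wT$ extends to $\overline{\mc E}$.

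By Theorem \ref{hk}, the bundle $\overline{\mc E}$ is equivariantly isomorphic to
$\CC^{n+1}\times G$, where $\wT$ acts on $G$ through a homomorphism $\rho$. Restricting to $U$ and
dividing by the scalars gives a holomorphic isomorphism $\mc E\cong\mc E_\rho$. It is algebraic
by GAGA.

An equivariant isomorphism $\mc E_\rho\to\mc E_{\rho'}$ is given by a morphism $f:U\to G$ with
$f(tx)\rho(t)=\rho'(t)f(x)$. This morphism extends over $0$, and $f(0)$ conjugates $\rho$ into
$\rho'$.

Finally, in case (1) each $\mc E(W_j)$ is a sum of copies of one line bundle. So the image of the
scalars under $\rho$ acts by scalars on each $W_j$. Since $W$ is faithful, this image is central.
\end{proof}

\begin{remark}\label{open}
Two questions remain open. First, let $d=1$ and let $E$ be an unstable bundle with $2r\le n$. We
have shown that $E$ has the Chern classes and isotropy weights of a split bundle, and that it is
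not simple if $r\ge2$ and the fixed points are isolated. We have not shown in general that it
splits. By Lemma \ref{line}, it would be enough to find one line on which its splitting type is
$(\ell_1(e),\ldots,\ell_r(e))$. Secondly, the bound $n\ge r(r-1)^2/2$ enters only in the count of
lines that proves Theorem \ref{main}(2). We do not know whether it can be dropped for $r\ge4$.
\end{remark}

\end{document}
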